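\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\Ham}{\mathcal H}
\newcommand{\FP}{\mathfrak L}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title[Large deviations for the Lenard--Balescu equation]{Large deviations for the Lenard--Balescu equation from Newtonian particles with vanishing noise}
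\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study weakly interacting Newtonian particles in three dimensions, with positions perturbed by a vanishing Brownian noise, on the collisional time scale. Feliachi and Bouchet predicted that path large deviations from the Lenard--Balescu equation are governed by an explicit logarithmic Hamiltonian. We prove their formula for this system: a local upper bound holds at every linearly stable path, and the matching lower bound holds at every smooth solution of the biased kinetic equation. We assume neither short times nor closeness to equilibrium, and the noise may vanish as a power of the number of particles. The main tool is a nonlinear version of the doubled corrector problem of Bezemek and Spiliopoulos. We solve it explicitly, and the trace of its solution is the predicted Hamiltonian.
\end{abstract}
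\maketitle

\section{Introduction}

This paper computes the probability that a weakly interacting gas departs from its kinetic equation. The gas consists of $N$ particles on the torus $\mathbb T=(\R/L\mathbb Z)^3$, at density $\Lambda=N/L^3$, moving according to
\begin{equation}\label{eq:system}
dX^j_t=V^j_t\,dt+\sqrt{2\nu}\,dB^j_t,\qquad dV^j_t=E(X^j_t)\,dt,\qquad E(x)=-\frac1\Lambda\sum_{i=1}^N\nabla W_L(x-X^i_t).
\end{equation}
Here $W_L$ is the periodization of a smooth even potential $W$, and the $B^j$ are independent standard Brownian motions in $\R^3$. The empirical measures are
\[
\mu_t=\frac1N\sum_{j=1}^N\delta_{(X^j_t,V^j_t)},\qquad g_t=\frac1N\sum_{j=1}^N\delta_{V^j_t}.
\]
We let $\Lambda\to\infty$, $L\to\infty$ and $\nu\to0$ together.

A spatially homogeneous state produces no mean force, so \eqref{eq:system} is a slow-fast system. The spatial fluctuations of $\mu_t$ are fast, while $g_t$ moves on the scale $\tau=t/\Lambda$. Kinetic theory describes the typical motion by the Lenard--Balescu equation
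\begin{equation}\label{eq:LB}
\partial_\tau f=\nabla\cdot\iint\frac{\pi\widehat W(k)^2\,k\otimes k}{|\eps[f]|^2}\,\delta(k\cdot(v-v_*))\,(f_*\nabla f-f\nabla_*f_*)\,dv_*\frac{dk}{(2\pi)^3},
\end{equation}
in which the dielectric function $\eps[f]$ is evaluated at wave number $k$ and frequency $k\cdot v$. Feliachi and Bouchet \cite{FB} predicted that the gas stays close to another homogeneous stable path $f$ with probability $e^{-NI(f)+o(N)}$. The action $I$ is generated by an explicit Hamiltonian $H(f,p)$, recalled in \eqref{eq:H}. Although \eqref{eq:LB} is a diffusion equation, $H$ is not quadratic in $p$. Their derivation, for $\nu=0$, assumes the quasilinear approximation and mixing of the fast motion, and they point out that it is not a proof. Our goal is to prove their formula for \eqref{eq:system}.

Large deviations in kinetic theory are best understood for the Boltzmann equation. They were obtained for a stochastic model in \cite{Re}, and for hard spheres at short times in \cite{BGSS}. In \cite{BGSS} the lower bound is restricted to solutions of a biased equation. For Kac's model, \cite{He} shows that some restriction is necessary. For the Lenard--Balescu theory, the rigorous literature concerns typical behavior. The correction to the mean field is identified at times much shorter than $\Lambda$ in \cite{Du,DSR}. The kinetic time is reached for a tagged particle, with a linear limit equation, in a truncated hierarchy in \cite{DLB} and in a free background gas in \cite{BLB}. Well-posedness of \eqref{eq:LB} is due to \cite{DW}. The large deviation theory \cite{FB0,FB,EFB} is formal, and we know of no proof of the formula of \cite{FB} for any particle system.

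The starting point of our method is the \emph{doubled corrector problem} of Bezemek and Spiliopoulos \cite{BS}. To average a double sum over particles, they solve a Poisson equation for two copies of the fast generator, with the empirical measure as a parameter. The diagonal of the double sum appears there as a small error.

We develop this idea in three ways. First, at the exponential scale the doubled problem acquires a quadratic term. We solve the resulting equation for the linearized Vlasov generator, and show that over kinetic times its diagonal survives and equals $H$ (Proposition \ref{prop:riccati}). Second, we remove the quasilinear approximation: the neglected terms are absorbed by the dissipation of a second doubled corrector. The same correctors keep the tilted dynamics homogeneous (Lemma \ref{lem:apriori}). Third, we prove stability estimates for the biased kinetic equation that are uniform when $\nu L\ge1$. These allow the noise to vanish polynomially in $N$.

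Several other ideas are borrowed. Perturbed test functions for nonlinear generators are treated in \cite{FK}, and the tilting scheme is that of \cite{KOV}. Riccati equations for slow variables driven quadratically by a fast linear process appear in \cite{BGTV}. In finite dimensions, trace identities such as \eqref{eq:trace} are known in control theory \cite{MG}. The use of $\partial_s+\partial_{s'}$ on resolvent kernels goes back to \cite{KLM}. Radon transform estimates for \eqref{eq:LB} are used in \cite{DW}. Adding a noise that leaves no trace in the limit follows \cite{OVY,ST}.

The result has limits. It does not cover $\nu=0$ or the Coulomb potential. The upper bound is local: as in \cite{FB}, it concerns trajectories that stay close to homogeneous stable states. The lower bound, as in \cite{BGSS}, is for solutions of the biased equation.

Section \ref{sec:notation} fixes notation and assumptions. Section \ref{sec:main} states the theorem, and Section \ref{sec:form} discusses the rate function and examples. Section \ref{sec:overview} sets up the method and Section \ref{sec:corrector} constructs the correctors. Sections \ref{sec:apriori} and \ref{sec:limit} analyze the tilted system, and Section \ref{sec:bounds} proves the two bounds. Section \ref{sec:conclusions} lists open questions. The appendices, which are independent of Sections \ref{sec:overview}--\ref{sec:bounds}, contain the deterministic estimates.

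\section{Notation, Topologies, and Assumptions}\label{sec:notation}

We write $\hat u(\eta)=\int e^{-i\eta\cdot v}u(dv)$, $w=\widehat W$ and $\la v\ra=(1+|v|^2)^{1/2}$. The pairing of a measure with a function is $\la u,\varphi\ra$. We use the norms
\[
|u|_{-n}=\sup\{|\la u,\varphi\ra|:\varphi\in C_b^\infty(\R^3),\ \|\varphi\|_{C^n}\le1\},\qquad
\|u\|_s^2=\sum_{n\le s}\int\la v\ra^4|\nabla^nu|^2dv .
\]
The second norm defines the space $X^s$, and $X^0\subset L^1$. The norm of $H^s_{\rm ul}$ is the supremum of the $H^s$ norms over unit cubes. For measures on $\mathbb T\times\R^3$, $d$ is the distance dual to the $C^1$ norm. We identify a velocity distribution $f$ with $L^{-3}dx\otimes f$, so that $d(g_t,f)=|g_t-f|_{-1}\le d(\mu_t,f)$.

Fix $T>0$. Let $\mathcal X\subset C([0,T];X^2)$ be the set of paths of probability densities, and let $B(f,r)$ be its open balls. For $\mathcal O\subset\mathcal X$ we consider the event
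\[
\{\mu\in\mathcal O^\delta\}=\Big\{\sup_{\tau\le T}d(\mu_{\Lambda\tau},f_\tau)<\delta\ \text{ for some }f\in\mathcal O\Big\}.
\]
A \emph{bias} is a real function $p\in C^1([0,T];C_b^\infty(\R^3))$.

The next definitions depend on a pair $(\nu,\lambda)$, where $\lambda$ is a measure on wave numbers. The \emph{continuum parameters} are $\nu=0$ and $\lambda=dk/(2\pi)^3$. \emph{Lattice parameters} are $1/L\le\nu\le1$ and $\lambda=L^{-3}\sum_{k\in\mathbb K}\delta_k$, where $\mathbb K=\frac{2\pi}L\mathbb Z^3\setminus\{0\}$.

For $k\ne0$ put $\hat k=k/|k|$, $\partial=\hat k\cdot\nabla$ and $h=\nu|k|$. Let $P_h(z)=h/(\pi(h^2+z^2))$, with $P_0$ the Dirac mass. The smoothed Radon transform $R=R_k$ and its adjoint are
\[
Ru(z)=\int P_h(z-\hat k\cdot v)\,u(dv),\qquad R^*a(v)=(P_h*a)(\hat k\cdot v).
\]
As functions of $k$ and of the phase velocity $z$, define
\begin{align*}
\eps[f]&=1+w(k)\int_0^\infty re^{(iz-h)r}\hat f(r\hat k)\,dr\qquad(\im z\ge0),\\
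\Theta_1&=R(\partial f)\,R(f\partial p)-Rf\,R(\partial p\,\partial f),\qquad
\Theta_2=Rf\,R(f(\partial p)^2)-R(f\partial p)^2,\\
\Delta[f,p]&=|\eps|^2-4\pi^2w^2(\Theta_1+\Theta_2).
\end{align*}

\begin{defi}
The pair $(f,p)$ is \textbf{$\kappa$-admissible} if, for all $k\neq0$, $|\eps|\ge\kappa$ on $\{\im z\ge0\}$ and $\Delta\ge\kappa$ on $\R$. A bias $p$ is \textbf{admissible along} a path $f$ if there is $\kappa>0$ such that $(f_\tau,p_\tau)$ is $\kappa$-admissible for all $\tau$. The path is \textbf{stable} if $p=0$ is admissible along it.
\end{defi}

Thus stability is the uniform Penrose condition. For admissible pairs set
\begin{align}
H(f,p)&=-\frac1{4\pi}\int\lambda(dk)\,|k|\int_\R\log\frac{\Delta[f,p]}{|\eps[f]|^2}\,dz,\label{eq:H}\\
J(f,p)&=\la f_T,p_T\ra-\la f_0,p_0\ra-\int_0^T\big(\la f_\tau,\partial_\tau p_\tau\ra+H(f_\tau,p_\tau)\big)d\tau .\notag
\end{align}
For the continuum parameters and $\omega=|k|z$, \eqref{eq:H} is formula (3)--(4) of \cite{FB}, with the sum over $k$ replaced by its large-box limit.

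The derivative of $H(f,\cdot)$ at $p$ in the direction $\varphi$ is $\la f,\FP_{f,p}\varphi\ra$, where $\FP_{f,p}\varphi=\nabla\cdot(A\nabla\varphi)+\beta\cdot\nabla\varphi$ and
\begin{equation}\label{eq:coefficients}
\begin{aligned}
A&=\pi\int\lambda(dk)\,|k|w^2\,\hat k\otimes\hat k\;R^*\Big[\frac{Rf}\Delta\Big]\ge0,\\
\beta&=2A\nabla p+\pi\int\lambda(dk)\,|k|w^2\,\hat k\;R^*\Big[\frac{R(\partial f)-2R(f\partial p)}\Delta\Big].
\end{aligned}
\end{equation}
The \emph{biased equation} is
\begin{equation}\label{eq:biased}
\partial_\tau f=\FP_{f,p}^*f=\nabla\cdot(A\nabla f-\beta f).
\end{equation}
For the continuum parameters and $p=0$ it is \eqref{eq:LB}.

\begin{defi}
A path $f\in\mathcal X$ is \textbf{regular} if it belongs to $C([0,T];X^s)$ for all $s$, $f_0$ has a finite second moment, and $f$ solves \eqref{eq:biased} for some bias $p$ admissible along $f$.
\end{defi}

Our assumptions are as follows. The constant $q$ in A3) is absolute.
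\begin{enumerate}[label=A\arabic*)]
\item $W$ is a real, even Schwartz function on $\R^3$.
\item The pairs $(X^j_0,V^j_0)$ are independent of each other and of the noise. Their law is $L^{-3}dx\otimes f^{\rm in}$, for a probability density $f^{\rm in}$.
\item The sequences $\nu=\nu_N\le1$, $L=L_N$ and $\delta_N$ satisfy
\[
\nu\to0,\qquad\nu L\ge1,\qquad N^{-1/2000}\le\delta_N\le L^{-q}.
\]
\end{enumerate}

\begin{remark}
One may take $L=1/\nu=N^c$ for any sufficiently small $c>0$. The number $\delta_N$ is the resolution at which the atomic measure $\mu$ is compared with a density. We have not optimized any exponent.
\end{remark}

Constants $C$ may depend on $W,T,\kappa$ and on bounds for the given path and bias, but not on $N,\nu,L,k$. We write $\Pi$ for a quantity $CL^n$ and $\Pi_k$ for a quantity $C(L\la k\ra)^n$, where $n$ is an \emph{absolute} exponent. All of these may change from line to line. Only finitely many exponents $n$ occur, and $q$ is taken to be $100$ times the largest. Then A3) gives
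\begin{equation}\label{eq:small}
\Pi\delta_N\to0,\qquad\Pi\le N^{10^{-5}}\quad\text{for large }N.
\end{equation}

\section{Main Results}\label{sec:main}

In this section and the next we use the continuum parameters. For a stable path $f\in\mathcal X$, define
\[
I(f)=\Ent(f_0|f^{\rm in})+\sup\{J(f,p):p\text{ admissible along }f\},
\]
where $\Ent$ is relative entropy.

\begin{thm}\label{thm:main}
Assume A1)--A3), and let $T>0$.
\begin{enumerate}[label=(\roman*)]
\item For every stable $f\in\mathcal X$,
\[
\lim_{r\downarrow0}\limsup_{N\to\infty}\frac1N\log\Prob\big(\mu\in B(f,r)^{\delta_N}\big)\le-I(f).
\]
Hence $\limsup_N\frac1N\log\Prob(\mu\in\mathcal C^{\delta_N})\le-\inf_{\mathcal C}I$ for every compact set $\mathcal C\subset\mathcal X$ of stable paths.
\item For every open $\mathcal O\subset\mathcal X$,
\[
\liminf_{N\to\infty}\frac1N\log\Prob\big(\mu\in\mathcal O^{\delta_N}\big)\ge-\inf\{I(f):f\in\mathcal O\text{ regular}\}.
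\]
\item If $f$ is regular with bias $p$, then $I(f)=\Ent(f_0|f^{\rm in})+J(f,p)$, and
\[
\lim_{r\downarrow0}\liminf_{N\to\infty}\frac1N\log\Prob\big(\mu\in B(f,r)^{\delta_N}\big)=\lim_{r\downarrow0}\limsup_{N\to\infty}\frac1N\log\Prob\big(\mu\in B(f,r)^{\delta_N}\big)=-I(f).
\]
\end{enumerate}
\end{thm}

\begin{remark}
The proof also applies with fixed lattice parameters, with no need for $\delta_N$. If $f$ is regular for those parameters, Propositions \ref{prop:upper} and \ref{prop:lower} show that $N^{-1}\log\Prob(\sup_\tau d(\mu_{\Lambda\tau},f_\tau)<\delta)$ tends to $-\Ent(f_0|f^{\rm in})-J(f,p)$ as $N\to\infty$ and then $\delta\to0$. Here $J$ is the lattice functional.
\end{remark}

\section{On the form of the rate function}\label{sec:form}

Along a regular path, \eqref{eq:biased} gives $J(f,p)=\int_0^T(\la f,\FP_{f,p}p\ra-H(f,p))\,d\tau$. Since $\Theta_1$ is linear and $\Theta_2$ is quadratic in $p$, this reads
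\[
J(f,p)=\frac1{4\pi}\int_0^Td\tau\int\lambda(dk)|k|\int_\R\Big(\frac{|\eps|^2}\Delta-1-\log\frac{|\eps|^2}\Delta+\frac{4\pi^2w^2\Theta_2}\Delta\Big)dz .
\]
The integrand is nonnegative, because $\Theta_2\ge0$ by the Cauchy--Schwarz inequality. The following examples show that regular paths are plentiful.

\begin{example}[Far from equilibrium]
Let $f_0$ be a Schwartz density and $p$ a bias such that $(f_0,p_0)$ is admissible. By Proposition \ref{prop:wellposed}(i), they generate a regular path on some interval $[0,T]$. No smallness of $p$ is required beyond admissibility.
\end{example}

\begin{example}[Long times]
Suppose \eqref{eq:LB} has a regular solution on $[0,T]$. By Proposition \ref{prop:wellposed}(ii), every bias in a neighborhood of $0$ generates a regular path on the whole of $[0,T]$.

Near equilibrium $T$ is arbitrary. Let $W$ be isotropic with $w\ge0$, so that a centered Maxwellian $\mathsf m$ is stable. Let $f_0=\mathsf m+\sqrt{\mathsf m}\,\varphi\ge0$ have the mass, momentum and energy of $\mathsf m$, with $\varphi$ Schwartz and $\|\varphi\|_{H^4}$ small. By \cite[Theorem 1]{DW}, \eqref{eq:LB} has a global solution $\mathsf m+\sqrt{\mathsf m}\,\varphi_\tau$ with $\sup_\tau\|\varphi_\tau\|_{H^4}\le C\|\varphi\|_{H^4}$. This solution is stable by \eqref{eq:Z}. It is regular by uniqueness and \eqref{eq:tame}.
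\end{example}

\section{Overview of the approach and formulation of the tilted system}\label{sec:overview}

From here until the proof of Theorem \ref{thm:main} we use lattice parameters and write $\tau=t/\Lambda$. Let $\G$ be the space-time generator of \eqref{eq:system}, and set
\[
\Ham\Phi=e^{-\Phi}\G e^\Phi=\G\Phi+\nu|\nabla_X\Phi|^2 .
\]
The map $\Ham$ is convex. If $\Phi$ is $C^2$ in $X$ and $C^1$ in $(t,V)$, then
\[
\mathcal M_t(\Phi)=\exp\Big(\Phi_t-\Phi_0-\int_0^t\Ham\Phi\,dt'\Big)
\]
is a positive local martingale. When it is a martingale, tilting by it adds the feedback control $2\nu\nabla_X\Phi$ to the positions. The tilted generator $\G^\Phi=\G+2\nu\nabla_X\Phi\cdot\nabla_X$ satisfies
\begin{equation}\label{eq:tilted}
\G^\Phi\Psi\le e^{-\Psi}\G^\Phi e^\Psi=\Ham(\Phi+\Psi)-\Ham\Phi .
\end{equation}
We seek $\Phi=N\la g,p\ra+U$, with $U=o(N)$, such that $\Ham\Phi$ is close to $L^3(\la g,\partial_\tau p\ra+H(g,p))$. Then $\log\mathcal M_{\Lambda T}(\Phi)$ is close to $NJ(g,p)$. This gives the upper bound. The lower bound follows once the tilted system is shown to obey \eqref{eq:biased}.

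The fast variables are the spatial Fourier modes
\[
m_k(\psi)=\frac1N\sum_je^{-ik\cdot X^j}\psi(V^j),\qquad\rho_k=m_k(1),\qquad k\in\mathbb K.
\]
Put $\gamma=\gamma_k=\nu|k|^2\ge L^{-3}$. Since $E(x)=-\sum_{l\in\mathbb K}il\,w(l)\rho_le^{il\cdot x}$, we have
\begin{equation}\label{eq:modes}
\G m_k(\psi)=m_k(\mathcal L_k\psi)+n_k(\psi),
\end{equation}
where
\[
\mathcal L_k\psi=-(\gamma+ik\cdot v)\psi-iw(k)\la g,k\cdot\nabla\psi\ra,\qquad n_k(\psi)=-i\sum_{l\ne k}w(l)\rho_l\,m_{k-l}(l\cdot\nabla\psi).
\]
The quasilinear approximation consists in dropping $n_k$. Let $\mathbb K_+$ contain one element of each pair $\pm k$. The slow variable satisfies
\begin{equation}\label{eq:slow}
\G\,N\la g,p\ra=L^3\la g,\partial_\tau p\ra+N\sum_{k\in\mathbb K_+}y_k^*Q_ky_k,\quad
y_k=\begin{pmatrix}\rho_k\\m_k(k\cdot\nabla p)\end{pmatrix},\quad
Q_k=w(k)\begin{pmatrix}0&i\\-i&0\end{pmatrix}.
\end{equation}

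\section{The nonlinear doubled corrector problem}\label{sec:corrector}

In this section $g$ is a finitely supported probability measure and $(g,p)$ is $\kappa$-admissible. Constants depend on $p$ only through $\sup_\tau(\|p_\tau\|_{C^3}+\|\partial_\tau p_\tau\|_{C^3})$. We often omit the index $k$. For a function of $s\ge0$ we write $\tilde u(\omega)=\int_0^\infty e^{i\omega s}u(s)\,ds$.

\subsection{The frozen fast dynamics}

\begin{lemma}\label{lem:semigroup}
There is $a=1/\Pi\le1$, independent of $k$ and $g$, such that
\[
\|e^{s\mathcal L}\psi\|_{C^2}\le\Pi_ke^{-2as}\|\psi\|_{C^2}.
\]
If $\mathcal L'$ is built from another such measure $g'$, then
\[
\|(e^{s\mathcal L}-e^{s\mathcal L'})\psi\|_{C^2}\le\Pi_ke^{-as}|g-g'|_{-1}\|\psi\|_{C^2}.
\]
\end{lemma}
\begin{proof}
Let $G_s(v)=e^{-(\gamma+ik\cdot v)s}$ and $c(s)=iw\la g,k\cdot\nabla e^{s\mathcal L}\psi\ra$. The semigroup is determined by Duhamel's formula and a Volterra equation:
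\begin{equation}\label{eq:duhamel}
e^{s\mathcal L}\psi=G_s\psi-\int_0^sG_{s-r}c(r)\,dr,\qquad c+b*c=c_0.
\end{equation}
Here $c_0(s)=iw\la g,k\cdot\nabla(G_s\psi)\ra$ and $b(s)=iw\la g,k\cdot\nabla G_s\ra=|k|^2w\,se^{-\gamma s}\hat g(sk)$. Note that $1+\tilde b(\omega)=\eps[g](k,\omega/|k|)$.

On $\{\im\omega\ge-\gamma/2\}$ we have $|\tilde b'|\le16|k|^2|w|\gamma^{-3}\le CL^7$. Choose $a=L^{-7}/C$ so small that $4a\le\gamma$ and $|1+\tilde b|\ge\kappa/2$ on $\{\im\omega\ge-2a\}$. By the Paley--Wiener theorem, $\|e^{2as}c\|_{L^2}\le2\kappa^{-1}\|e^{2as}c_0\|_{L^2}$. Since $\|G_s\|_{C^2}\le\Pi_ke^{-3\gamma s/4}$, the first bound follows from \eqref{eq:duhamel} and the Cauchy--Schwarz inequality. The second follows from the first and
\[
(e^{s\mathcal L}-e^{s\mathcal L'})\psi=-iw\int_0^s\la g-g',k\cdot\nabla e^{r\mathcal L'}\psi\ra\,e^{(s-r)\mathcal L}1\,dr.\qedhere
\]
\end{proof}

Define a column vector and three $2\times2$ matrices by
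\begin{gather*}
\psi_s=\begin{pmatrix}e^{s\mathcal L}1\\e^{s\mathcal L}(k\cdot\nabla p)\end{pmatrix},\qquad
S(\omega)=2\gamma\la g,\tilde\psi(\omega)\tilde\psi(\omega)^*\ra,\\
\Sigma(s,s')=2\gamma\la g,\psi_s\psi_{s'}^*\ra,\qquad
\Gamma(s,s')=\int_0^{s\wedge s'}\Sigma(s-r,s'-r)\,dr .
\end{gather*}
We view $\Sigma$ and $\Gamma$ as integral operators on $L^2(\R_+;\mathbb C^2)$, with inner product $(o,o')=\int o^*o'\,ds$. By Lemma \ref{lem:semigroup}, $\Sigma$ is trace class, $|\Gamma(s,s')|\le\Pi_ke^{-a|s-s'|}$, and $S$ is integrable and bounded by $\Pi_k$.

\begin{lemma}\label{lem:det}
For real $\omega=|k|z$, $\det(1-QS(\omega))=\Delta/|\eps|^2$.
\end{lemma}
\begin{proof}
We have $\tilde G=(\gamma+i(k\cdot v-\omega))^{-1}$. Put $\phi=k\cdot\nabla p$ and
\[
P=\pi^{-1}\re\tilde G=\pi^{-1}\gamma|\tilde G|^2=|k|^{-1}P_h(z-\hat k\cdot v),\qquad F_j=\la g,P\phi^j\ra,\qquad F'_j=\la g,k\cdot\nabla(P\phi^j)\ra.
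\]
Then $\Theta_1=F_0F_1'-F_0'F_1$ and $\Theta_2=F_0F_2-F_1^2$. By \eqref{eq:duhamel}, with $\tilde c=iw\la g,k\cdot\nabla(\tilde G\phi)\ra/\eps$,
\[
\tilde\psi=\mathsf M\begin{pmatrix}\tilde G\\\tilde G\phi\end{pmatrix},\qquad
\mathsf M=\begin{pmatrix}1/\eps&0\\-\tilde c&1\end{pmatrix},\qquad
S=2\pi\,\mathsf M\begin{pmatrix}F_0&F_1\\F_1&F_2\end{pmatrix}\mathsf M^*.
\]
Hence $\det(QS)=-4\pi^2w^2\Theta_2/|\eps|^2$. From $\eps=1+iw\la g,k\cdot\nabla\tilde G\ra$ we get $\im(1/\eps)=-\pi wF_0'/|\eps|^2$. Likewise $\im(\bar{\tilde c}/\eps)=-\pi wF_1'/|\eps|^2$. Therefore
\[
\tr(QS)=2w\im S_{12}=4\pi w\im\frac{F_1-\bar{\tilde c}F_0}\eps=\frac{4\pi^2w^2\Theta_1}{|\eps|^2}.
\]
Finally, $\det(1-QS)=1-\tr(QS)+\det(QS)$.
\end{proof}

\subsection{Solution of the corrector problem}

\begin{prop}\label{prop:riccati}
For $0\le\theta\le1$ the operator $K^\theta=(1-\theta Q\Gamma)^{-1}Q$ is well defined, self-adjoint and nondecreasing in $\theta$, and $\|K^\theta\|\le\Pi_k|w|$. The operator $K=K^1$ satisfies
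\begin{gather}
2\re(\partial_so,Ko)+(Ko,\Sigma Ko)+o(0)^*Qo(0)=0\qquad\text{for }o\in H^1(\R_+;\mathbb C^2),\label{eq:riccati}\\
\tr(K\Sigma)=-\frac{|k|}{2\pi}\int_\R\log\frac\Delta{|\eps|^2}\,dz.\label{eq:trace}
\end{gather}
\end{prop}
\begin{proof}
\emph{Existence.} We have $\Gamma=\mathsf T\mathsf T^*$, where $\mathsf Tu(s)=\sqrt{2\gamma}\int_0^s\la g,\psi_{s-r}u(r)\ra\,dr$ for $u\in L^2(\R_+;L^2(g))$. This is a causal convolution whose symbol satisfies $\tilde{\mathsf T}\tilde{\mathsf T}^*=S$. The nonzero eigenvalues of $\tilde{\mathsf T}^*Q\tilde{\mathsf T}$ are those of $QS$.

The eigenvalues of $QS$ are real, and $\det(QS)\le0$, so they satisfy $\lambda_-\le0\le\lambda_+$. Lemma \ref{lem:det} gives $(1-\lambda_+)(1-\lambda_-)\ge1/\Pi$. As $|\lambda_-|\le\Pi_k$, we obtain $\lambda_+\le1-1/\Pi_k$. By Plancherel's theorem, $\mathsf T^*Q\mathsf T\le1-1/\Pi_k$. The first assertions now follow from the spectral theorem and
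\[
K^\theta=Q+Q\mathsf T\,\theta(1-\theta\mathsf T^*Q\mathsf T)^{-1}\mathsf T^*Q .
\]

\emph{Proof of \eqref{eq:riccati}.} The kernel $\Gamma$ vanishes when $s=0$ or $s'=0$, and $(\partial_s+\partial_{s'})\Gamma=\Sigma$. Since $g$ has finite support, the first derivatives of $\Gamma$ are $O(e^{-a|s-s'|})$. Thus $\Gamma$ maps $L^2$ to $H^1$, and $\partial_s\Gamma\xi=\Gamma\partial_s\xi+\Sigma\xi$ for $\xi\in H^1$.

Let $\xi=Ko$ and $\zeta=o+\Gamma\xi$. Then $\xi=Q\zeta\in H^1$ and $\xi(0)=Qo(0)$. Using $(\xi,\partial_s\zeta)=(\zeta,\partial_s\xi)$, we find
\[
(\xi,\partial_so)=(\xi,\partial_s\zeta)-(\Gamma\xi,\partial_s\xi)-(\xi,\Sigma\xi)=(o,\partial_s\xi)-(\xi,\Sigma\xi).
\]
Add $(\partial_so,\xi)$ to both sides and use $(\partial_so,\xi)+(o,\partial_s\xi)=-o(0)^*\xi(0)$.

\emph{Proof of \eqref{eq:trace}.} Let $\Gamma_n$ be the kernel of $(Q\Gamma)^n$. Because $\Gamma$ vanishes on the boundary, integration by parts gives
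\[
(\partial_s+\partial_{s'})\Gamma_n=\sum_{j=0}^{n-1}(Q\Gamma)^jQ\Sigma(Q\Gamma)^{n-1-j}.
\]
Take the matrix trace and integrate along the diagonal. Since $\Gamma_n(0,0)=0$,
\[
n\tr\big((Q\Gamma)^{n-1}Q\Sigma\big)=\lim_{s\to\infty}\tr\Gamma_n(s,s)=\frac1{2\pi}\int\tr\big((QS)^n\big)d\omega .
\]
The last step is dominated convergence: as $r\to\infty$, $\Gamma(s+r,s'+r)$ tends to the convolution kernel with symbol $S$. Multiply by $\theta^n/n$ and sum over $n$. For small $\theta$ this gives
\[
\theta\tr(K^\theta\Sigma)=-\frac1{2\pi}\int\log\det(1-\theta QS)\,d\omega.
\]
By the first part, both sides are real analytic on a neighborhood of $[0,1]$. Take $\theta=1$ and apply Lemma \ref{lem:det}.
\end{proof}

\begin{remark}
Put $\chi(v,\bar v)=(\psi_\cdot(\bar v),K\psi_\cdot(v))$. Polarizing \eqref{eq:riccati} gives
\[
(\mathcal L^v+\overline{\mathcal L}{}^{\bar v})\chi+2\gamma\int\chi(v,v')\chi(v',\bar v)\,g(dv')=-\psi_0(\bar v)^*Q\psi_0(v).
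\]
Without the quadratic term, this is a doubled corrector problem in the sense of \cite{BS}. Its diagonal contribution is $2\gamma\int\chi(v,v)g(dv)=\tr(K\Sigma)$.
\end{remark}

\subsection{An ergodic-type estimate at the exponential scale}

We now build $\psi_k$ and $K_k$ from the current empirical measure $g$ and from $p_\tau$. Define
\[
o_k(s)=m_k(\psi_{k,s}),\qquad U^p=N\sum_{k\in\mathbb K_+}(o_k,K_ko_k),\qquad\Phi^p=N\la g,p_\tau\ra+U^p.
\]
Replacing $p$ by $\theta p$ multiplies $\psi$ by $\mathsf D=\operatorname{diag}(1,\theta)$, and $\mathsf DQ\mathsf D=\theta Q$. Hence
\begin{equation}\label{eq:monotone}
U^{\theta p}=\theta N\sum_{k\in\mathbb K_+}(o_k,K^\theta_ko_k)\le\theta U^p,\qquad0\le\theta\le1.
\end{equation}

To measure errors, let $\varpi_k=|w(k)|^{1/2}+e^{-|k|}$. For each $n$ we have $\la k\ra^n|w|\le C\varpi_k$ and $\sum_k\la k\ra^n\varpi_k\le CL^3$. Set $\|o\|_a^2=\int_0^\infty e^{as}|o|^2ds$ and $\Omega=(1+|k|^2+L^{-4}|\eta|^2)^{-5}$, and define
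\begin{gather*}
\mathcal N=N\sum_{k\in\mathbb K}\int\Omega\,|m_k(e^{-i\eta\cdot v})|^2d\eta,\qquad
D'=N\sum_{k\in\mathbb K_+}\varpi_k\big(|\rho_k|^2+\|o_k\|_a^2\big),\\
D^p=1+\mathcal N+D'.
\end{gather*}

\begin{prop}\label{prop:ergodic}
There are a number $1\le M\le\Pi$ and a function $Y^p\ge\mathcal N/M$ with the following property. If $\delta\le1/M$, $d(\mu,g)\le\delta$ and $(g,p_\tau)$ is $\kappa$-admissible, then
\begin{gather}
\big|\Ham\Phi^p-L^3\big(\la g,\partial_\tau p\ra+H(g,p)\big)\big|\le M\delta D^p,\label{eq:HPhi}\\
\Ham Y^p\le M-D^p/M,\label{eq:HY}\\
|U^p|+Y^p\le M\min(D^p,N\delta^2),\qquad\nu|\nabla_XU^p|^2\le MD^p.\label{eq:size}
\end{gather}
\end{prop}
\begin{proof}
For $k\ne0$ we have
\begin{equation}\label{eq:mk}
|m_k(\psi)|\le C\delta\la k\ra\|\psi\|_{C^1}.
\end{equation}
Let $\mathfrak e=\sum_l\la l\ra^2|w(l)||\rho_l|$. Then $|E|\le\mathfrak e$, and the Cauchy--Schwarz inequality gives
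\begin{equation}\label{eq:CS}
N\mathfrak e^2+N\Big(\sum_{k\in\mathbb K_+}\Pi_k\varpi_k\|o_k\|_a\Big)^2\le\Pi D'.
\end{equation}

\emph{Step 1: quadratic forms.} Let $U=N\sum_{\mathbb K_+}(o_k,K_ko_k)$, where $K_k$ is either the operator of Proposition \ref{prop:riccati} or multiplication by $\varpi_ke^{as}$. In both cases $|(o,K_ko')|\le\Pi\varpi_k\|o\|_a\|o'\|_a$. The function $U$ is smooth in $X$. It is $C^1$ in $(t,V)$, since the data in \eqref{eq:duhamel} are.

Let a dot denote the action of $\G$ through the parameters $(g,p_\tau)$. These carry no noise, $|\dot g|_{-1}\le C\mathfrak e$, and $\dot p=\Lambda^{-1}\partial_\tau p$. In the first case $\dot K=K\dot\Gamma K$, and in the second $\dot K=0$. So Lemma \ref{lem:semigroup} gives
\[
\|\dot\psi_s\|_{C^2}\le\Pi_ke^{-as}(\mathfrak e+\Lambda^{-1}),\qquad\|\dot K_k\|\le\Pi\varpi_k(\mathfrak e+\Lambda^{-1}).
\]
By \eqref{eq:modes}, $\G o_k=\partial_so_k+n_k(\psi)+m_k(\dot\psi)$. By \eqref{eq:mk},
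\[
\|o_k\|_a\le\Pi_k\delta,\qquad\|n_k(\psi)\|_a+\|m_k(\dot\psi)\|_a\le\Pi_k\delta(\mathfrak e+\Lambda^{-1}).
\]
The second order term in the product rule is
\[
2\nu N\sum_j(\nabla_{X^j}o_k,K_k\nabla_{X^j}o_k)=2\gamma\la g,(\psi,K_k\psi)\ra=\tr(K_k\Sigma_k).
\]
Using \eqref{eq:CS} and $\sqrt N/\Lambda\le L^3$, we conclude that
\begin{equation}\label{eq:GU}
\G U=\sum_{\mathbb K_+}\big[2N\re(\partial_so_k,K_ko_k)+\tr(K_k\Sigma_k)\big]+O(\Pi\delta D^p).
\end{equation}

Next let $\vartheta_k(v)=(K_ko_k,\psi_k(v))$, so that $\|\vartheta_k\|_{C^1}\le\Pi_k\varpi_k\|o_k\|_a$. Then
\[
\nabla_{X^j}U=2\re\sum_{\mathbb K_+}(-ik)e^{-ik\cdot X^j}\vartheta_k(V^j).
\]
By \eqref{eq:CS}, $\nu|\nabla_XU|^2\le\Pi D^p$. Expand the square and sum over $j$. The terms without an oscillating factor give $N\sum2\gamma_k\la g,|\vartheta_k|^2\ra$. Every other term contains a mode $m_{k\pm k'}$ with $k\pm k'\ne0$, and gains a factor $\delta$ by \eqref{eq:mk}. Thus
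\begin{equation}\label{eq:gradU}
\nu|\nabla_XU|^2=N\sum_{\mathbb K_+}(K_ko_k,\Sigma_kK_ko_k)+O(\Pi\delta D^p).
\end{equation}

\emph{Step 2: proof of \eqref{eq:HPhi}.} Add \eqref{eq:slow}, \eqref{eq:GU} and \eqref{eq:gradU} for $U=U^p$. Since $o_k(0)=y_k$, all the terms quadratic in $o_k$ cancel by \eqref{eq:riccati}. The integrand in \eqref{eq:H} is invariant under $(k,z)\mapsto(-k,-z)$. Hence \eqref{eq:trace} gives $\sum_{\mathbb K_+}\tr(K_k\Sigma_k)=L^3H(g,p)$.

\emph{Step 3: construction of $Y^p$.} Let $U'=N\sum_{\mathbb K_+}\varpi_k\|o_k\|_a^2$. Since $2\re(\partial_so,e^{as}o)=-|o(0)|^2-a\|o\|_a^2$, \eqref{eq:GU} gives
\[
\G U'\le\Pi-aD'+\Pi\delta D^p.
\]
For $m=m_k(e^{-i\eta\cdot v})$ we have directly $\G m=k\cdot\nabla_\eta m-\gamma m+O(|\eta|\mathfrak e)$. Moreover
\[
|k\cdot\nabla_\eta\Omega|\le5L^{-2}|k|\Omega\le\gamma\Omega,\qquad\sum_k\int\Omega\,(1+|k|+|\eta|)^2d\eta\le\Pi.
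\]
An integration by parts in $\eta$ therefore yields
\[
\G\mathcal N\le-L^{-3}\mathcal N+\Pi\sqrt{\mathcal ND'}+\Pi\le-\tfrac12L^{-3}\mathcal N+\Pi D'+\Pi .
\]
Also $\nu|\nabla_X\mathcal N|^2\le\Pi\mathcal N$. For $\iota'=1/\Pi$ small enough and $\delta\le1/\Pi$, it follows that
\[
\G(U'+\iota'\mathcal N)\le\Pi-D^p/\Pi,\qquad\nu|\nabla_X(U'+\iota'\mathcal N)|^2\le\Pi D^p .
\]
So $Y^p=\iota(U'+\iota'\mathcal N)$ satisfies \eqref{eq:HY} for $\iota=1/\Pi$ small enough. The bounds \eqref{eq:size} follow from the definitions, \eqref{eq:mk} and Step 1.
\end{proof}

\section{A priori bounds for the tilted system}\label{sec:apriori}

In this section and the next, $f=f^N$ is a regular path for the lattice parameters. We assume that $f_0$ and the bias $p$ do not depend on $N$, that $p$ is $\kappa$-admissible along $f$, and that $f$ is bounded in each $C([0,T];X^s)$ uniformly in $N$. We also assume $L^q\le N^{1/2000}$ and take $N$ large. Put $\delta'=N^{-1/20}$, $\delta''=N^{-1/1000}$ and
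\[
\sigma=\Lambda T\wedge\inf\{t:\ d(\mu_t,g_t)\ge\delta'\ \text{ or }\ |g_t-f_{t/\Lambda}|_{-1}\ge\delta''\}.
\]
By Lemma \ref{lem:measures}, every bias within $1/\Pi$ of $p$ in $C^2$ forms a $\kappa/4$-admissible pair with $g_t$ up to time $\sigma$. We use Proposition \ref{prop:ergodic} with $\kappa/4$ and $\delta=\delta'$.

Define $\Prob^p$ by drawing the initial velocities from $f_0$ in place of $f^{\rm in}$, and then tilting by $\mathcal M_\sigma(\Phi^p)$. This factor is set to $1$ if $\sigma=0$. For fixed $N$, $\nabla_X\Phi^p$ is bounded up to time $\sigma$, so $\Prob^p$ is a probability measure. We write $\G^p$ for the tilted generator, and $\E^p$ for the expectation restricted to $\{\sigma>0\}$.

\begin{lemma}\label{lem:apriori}
We have $\E^p\mathcal N_\sigma\le\Pi\log N$ and $\E^p\int_0^\sigma D^p\,dt\le\Pi N$. The second bound also holds for $D^{p+\varphi}$, uniformly over $\varphi\in C_b^\infty(\R^3)$ with $\|\varphi\|_{C^3}\le1/\Pi$.
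\end{lemma}
\begin{proof}
Given the initial velocities, $m_k(\psi)$ at time $0$ is an average of independent centered variables. So $N|m_k(\psi)|^2$ has conditional mean at most $\|\psi\|_\infty^2$, and $\E^pD_0^{p+\varphi}\le\Pi$.

Take $\alpha=1/\Pi$ small, $p^+=p/(1-\alpha)$, and
\[
\Psi=(1-\alpha)\Phi^{p^+}+\alpha Y^p-\Phi^p=(1-\alpha)U^{p^+}-U^p+\alpha Y^p .
\]
We have $D^{p^+}\le4D^p$. By \eqref{eq:monotone} and \eqref{eq:size}, $\mathcal N/\Pi\le\Psi\le\Pi D^p$. By \eqref{eq:tilted}, convexity, Proposition \ref{prop:ergodic} and $|H|\le\Pi$,
\[
\G^p\Psi\le e^{-\Psi}\G^pe^\Psi\le(1-\alpha)\Ham\Phi^{p^+}+\alpha\Ham Y^p-\Ham\Phi^p\le\Pi-\Big(\frac\alpha M-5M\delta'\Big)D^p\le\Pi-\frac{D^p}\Pi.
\]
Dynkin's formula for $\Psi$ gives the bound on $\int D^p$.

Moreover $\G^pe^\Psi\le e^\Psi(\Pi-\Psi/\Pi)\le e^\Pi$. So the conditional mean of $e^{\Psi_\sigma}$ given the initial state is at most $e^{\Psi_0}+\Lambda Te^\Pi$. Jensen's inequality gives $\E^p\Psi_\sigma\le\Pi\log N$.

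Finally, for $p'=p+\varphi$,
\[
\G^pY^{p'}\le\Ham Y^{p'}+\nu|\nabla_XU^p|^2\le M-D^{p'}/M+MD^p,
\]
and Dynkin's formula applies again.
\end{proof}

\begin{lemma}\label{lem:homogeneous}
The variable $\mathfrak m=\sup_{t\le\sigma}\la g_t,|v|^2\ra$ satisfies $\E^p\mathfrak m\le\Pi$. Moreover,
\[
\Prob^p\big(\sigma>0,\ d(\mu_\sigma,g_\sigma)<\delta'\big)\to1.
\]
\end{lemma}
\begin{proof}
The energy $\mathcal E=\frac12\sum_j|V^j|^2+\frac N2\sum_kw|\rho_k|^2$ is conserved by the Newtonian part of $\G$. Thus $\G\mathcal E=\nu\sum_k|k|^2w\,(1-N|\rho_k|^2)$, while $\nabla_{X^j}\mathcal E=-E(X^j)$. By \eqref{eq:size} and \eqref{eq:CS}, $|\G^p\mathcal E|+|\nabla_X\mathcal E|^2\le\Pi D^p$. Lemma \ref{lem:apriori} and Doob's inequality give $\E^p\sup_{t\le\sigma}\mathcal E\le\Pi N$. The potential energy is bounded by $\Pi N$ in absolute value, so $\E^p\mathfrak m\le\Pi$.

Let $\|F\|_{C^1(\mathbb T\times\R^3)}\le1$. Cut $F$ off at $|v|\sim\ell$ and mollify it at scale $1/\ell$. The result has $H^5$ norm at most $\Pi\ell^7$. By the definition of $\mathcal N$,
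\[
d(\mu,g)\le C\ell^{-1}+C\mathfrak m\ell^{-2}+\Pi\ell^7(\mathcal N/N)^{1/2}.
\]
With $\ell=N^{1/16}$ we get $\E^pd(\mu_\sigma,g_\sigma)\le\Pi N^{-1/16}\log N$. For the independent initial data, the same argument bounds the unrestricted mean of $d(\mu_0,f_0)$ by $\Pi N^{-1/16}$. Both bounds are $o(\delta')$ by \eqref{eq:small}.
\end{proof}

\section{Identification of the Limit}\label{sec:limit}

\begin{prop}\label{prop:limit}
$\Prob^p(\sigma=\Lambda T)\to1$.
\end{prop}
\begin{proof}
For $\tau\le\sigma/\Lambda$ define the residual
\[
r_\tau(\varphi)=\la g_{\Lambda\tau}-f_0,\varphi\ra-\int_0^\tau\la g_{\Lambda\tau'},\FP_{g,p}\varphi\ra\,d\tau' .
\]
First fix a real $\varphi$ with $\|\varphi\|_{C^3}\le1$. Put $\theta=\sqrt{\delta'}$, $p'=p\pm\theta\varphi$ and $\Psi=\Phi^{p'}-\Phi^p$. By \eqref{eq:size}, $\Psi=\pm N\theta\la g,\varphi\ra+O(\Pi N\delta'^2)$. By \eqref{eq:tilted}, \eqref{eq:HPhi} and \eqref{eq:taylor},
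\[
e^{-\Psi}\G^pe^\Psi=\pm L^3\theta\la g,\FP_{g,p}\varphi\ra+O\big(\Pi\theta^2+\Pi\delta'(D^p+D^{p'})\big).
\]
The exponential of $\Psi_t-\Psi_0-\int_0^te^{-\Psi}\G^pe^\Psi$, stopped at $\sigma$, is a positive $\Prob^p$-supermartingale starting from $1$. By the maximal inequality, the supremum of its logarithm has mean at most $1$. Divide by $N\theta$, and use both signs and Lemma \ref{lem:apriori}. Since $\E^p|r_0(\varphi)|\le N^{-1/2}$, we obtain
\begin{equation}\label{eq:residual}
\E^p\sup_\tau|r_\tau(\varphi)|\le\Pi\theta\|\varphi\|_{C^3}.
\end{equation}

We now make this uniform in $\varphi$. Let $\zeta_\ell$ be a smooth cutoff, equal to $1$ for $|v|\le\ell$ and to $0$ for $|v|\ge2\ell$. If $\|\varphi\|_{C^7}\le1$, then $|\widehat{\varphi\zeta_\ell}(\eta)|\le C\ell^3\la\eta\ra^{-7}$. By Fourier inversion and Lemma \ref{lem:measures},
\[
|r_\tau|_{-7}\le C\ell^3\int\la\eta\ra^{-7}|r_\tau(e^{i\eta\cdot v})|\,d\eta+\Pi(1+\mathfrak m)\ell^{-2}.
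\]
Take $\ell=\theta^{-1/5}$. Then \eqref{eq:residual} and Lemma \ref{lem:homogeneous} give $\E^p\sup_\tau|r_\tau|_{-7}\le\Pi\theta^{2/5}=\Pi N^{-1/100}$.

With probability tending to one, therefore, $\sigma>0$ and $\sup_\tau|r_\tau|_{-7}\le N^{-1/105}$. On this event Proposition \ref{prop:weak} gives $|g_\sigma-f_{\sigma/\Lambda}|_{-1}\le\Pi N^{-1/945}<\delta''$. Together with Lemma \ref{lem:homogeneous}, this shows that with probability tending to one neither threshold is reached at time $\sigma$. Hence $\sigma=\Lambda T$.
\end{proof}

\section{Large deviations upper and lower bounds}\label{sec:bounds}

\begin{prop}\label{prop:upper}
Let $p$ be $\kappa$-admissible along every path of $\mathcal O\subset\mathcal X$, for the lattice parameters, and fix $\varphi\in C_b^1(\R^3)$. For $\delta\le1/\Pi$,
\[
\frac1N\log\Prob(\mu\in\mathcal O^\delta)\le-\inf_{f\in\mathcal O}\big\{\la f_0,\varphi\ra-\log\la f^{\rm in},e^\varphi\ra+J(f,p)\big\}+\Pi\delta .
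\]
\end{prop}
\begin{proof}
Stop the dynamics when $d(\mu,g)$ reaches $3\delta$ or the admissibility constant of $(g,p_\tau)$ falls to $\kappa/4$. By Lemma \ref{lem:measures}, on the event $\{\mu\in\mathcal O^\delta\}$ this does not happen before time $\Lambda T$.

Let $\alpha=3M^2\delta\le1$ and $\Phi=(1-\alpha)\Phi^p+\alpha Y^p$. By convexity, \eqref{eq:HPhi} and \eqref{eq:HY}, the terms containing $D^p$ have a nonpositive sum, and
\[
\Ham\Phi\le(1-\alpha)L^3\big(\la g,\partial_\tau p\ra+H(g,p)\big)+\alpha M .
\]
Suppose $\mu$ stays within $\delta$ of $f\in\mathcal O$. Then \eqref{eq:size} and Lemma \ref{lem:measures} give
\[
\log\mathcal M_{\Lambda T}(\Phi)\ge(1-\alpha)NJ(g_{\Lambda\cdot},p)-\Pi N\delta\ge NJ(f,p)-\Pi N\delta .
\]
The stopped process $\mathcal M(\Phi)$, multiplied by $e^{N\la g_0,\varphi\ra}\la f^{\rm in},e^\varphi\ra^{-N}$, has mean at most one. It does not depend on $f$. Markov's inequality concludes the proof.
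\end{proof}

\begin{prop}\label{prop:lower}
In the setting of Section \ref{sec:apriori},
\[
\frac1N\log\Prob\Big(\sup_{\tau\le T}d(\mu_{\Lambda\tau},f_\tau)<N^{-1/2000}\Big)\ge-\Ent(f_0|f^{\rm in})-J(f,p)-o(1).
\]
\end{prop}
\begin{proof}
We may assume that the entropy is finite. By Proposition \ref{prop:limit}, Lemma \ref{lem:apriori} and the law of large numbers, there is an event $\mathcal A$ with $\Prob^p(\mathcal A)\ge1/2$ on which
\[
\sigma=\Lambda T,\qquad\int_0^{\Lambda T}D^pdt\le\Pi N,\qquad\frac1N\sum_j\log\frac{f_0}{f^{\rm in}}(V_0^j)\le\Ent(f_0|f^{\rm in})+o(1).
\]
On $\mathcal A$ we have $\sup_\tau d(\mu_{\Lambda\tau},f_\tau)\le\delta'+\delta''<N^{-1/2000}$. By \eqref{eq:HPhi}, \eqref{eq:size} and Lemma \ref{lem:measures}, we also have $\log\mathcal M_\sigma(\Phi^p)\le NJ(f,p)+\Pi N\delta''$ there. Thus
\[
\frac{d\Prob^p}{d\Prob}\le\exp\Big(N\big(\Ent(f_0|f^{\rm in})+J(f,p)+o(1)\big)\Big)\quad\text{on }\mathcal A,
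\]
and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $J_N$ for the lattice functional and $J$ for the continuum one.

Let $f$ be stable and let $p$ be admissible along it. By Lemma \ref{lem:consistency}, for small $r$ and large $N$, $p$ is uniformly admissible along all $f'\in B(f,r)$ for the lattice parameters. Moreover $J_N(f',p)\ge J(f,p)-Cr-o(1)$. Apply Proposition \ref{prop:upper} and \eqref{eq:small}, and let $N\to\infty$ and then $r\to0$. Optimize over $p$ and $\varphi$, using the variational formula for relative entropy. This proves the first bound in (i). The bound for compact sets follows from a finite cover.

Now let $f\in\mathcal O$ be regular with bias $p$. Proposition \ref{prop:wellposed}(ii) provides lattice solutions $f^N\to f$ that satisfy the hypotheses of Section \ref{sec:apriori}. They lie in $\mathcal O$ for large $N$, and $J_N(f^N,p)\to J(f,p)$ by Lemma \ref{lem:consistency}. By Proposition \ref{prop:lower},
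\[
\liminf_{N\to\infty}\frac1N\log\Prob(\mu\in\mathcal O^{\delta_N})\ge-\Ent(f_0|f^{\rm in})-J(f,p)\ge-I(f).
\]
This proves (ii). Taking $\mathcal O=B(f,r)$ and comparing with (i) proves (iii).
\end{proof}

\section{Conclusions and Future Work}\label{sec:conclusions}

We have shown that the Feliachi--Bouchet action is the exact exponential cost of regular paths for \eqref{eq:system}, on any kinetic time interval on which they exist. The cost does not depend on how the noise vanishes within A3).

The noise supplies the decay in Lemma \ref{lem:semigroup}, and the case $\nu=0$ remains open. A global upper bound would have to account for excursions through inhomogeneous or unstable states, which $H$ does not describe. It would also be of interest to prove the lower bound at paths whose optimal bias makes $\Delta$ vanish.

\appendix
\section{Estimates on the Collision Coefficients}

The quantities entering $H$, $A$ and $\beta$ form the vector
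\[
Z_k[f]=\big(\eps-1,\ Rf,\ R(\partial f),\ R(f\partial p),\ R(\partial p\,\partial f),\ R(f(\partial p)^2)\big),
\]
which is linear in $f$. We write $\bar\lambda(dk)=|k|w^2\lambda(dk)$. Unless stated otherwise, the estimates are uniform over the continuum parameters and all lattice parameters.

\begin{lemma}\label{lem:radon}
For integers $s\ge0$,
\begin{gather}
\sup_k\|R_ku\|_{H^s}\le C\|u\|_s,\qquad\int\|R_ku\|^2_{H^{s+1}}\bar\lambda(dk)\le C\|u\|_s^2,\label{eq:radon}\\
\Big\|\int R_k^*a_k\,\bar\lambda(dk)\Big\|^2_{H^{s+1}_{\rm ul}}\le C\int\|a_k\|^2_{H^s}\bar\lambda(dk).\label{eq:dual}
\end{gather}
\end{lemma}
\begin{proof}
The Fourier transform of $R_ku$ is $e^{-h|r|}\hat u(r\hat k)$. Tile $\R^3$ by unit cubes $\mathfrak q$. Since $H^2(\mathfrak q)\subset L^\infty$, we have $\sum_{\mathfrak q}\sup_{\mathfrak q}\la\eta\ra^{2s}|\hat u|^2\le C\|u\|_s^2$. A line meets each cube in a segment of bounded length, which gives the first bound.

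For the second it suffices to bound, uniformly in $\mathfrak q$,
\[
\int\bar\lambda(dk)\int\la r\ra^2e^{-2h|r|}\mathbf 1_{r\hat k\in\mathfrak q}\,dr.
\]
Let $\varrho=\operatorname{dist}(0,\mathfrak q)$. The case $\varrho\le1$ is clear. Otherwise the inner integral is at most $C\varrho^2e^{-\nu|k|\varrho}$, and it vanishes unless $k$ is within $C|k|/\varrho$ of a fixed line. In a dyadic shell $\ell\le|k|<2\ell$, such $k$ have $\lambda$-measure at most $C\ell(\ell/\varrho+1/L)^2$. In the continuum $1/L$ is replaced by $0$. Since $1/L\le\nu$, the total is at most
\[
C\sum_{\ell\text{ dyadic}}\Big(\ell^4\sup_{|k|\ge\ell}w^2+(\nu\ell\varrho)^2e^{-\nu\ell\varrho}\Big)\le C.
\]

For \eqref{eq:dual}, let $\zeta\in L^2$ be supported in a unit cube and let $n\le s+1$. Then $|\int\zeta\,\nabla^nR_k^*a_k|\le C\|a_k\|_{H^s}\|R_k\zeta\|_{H^1}$. The last norm is unchanged when $\zeta$ is translated. So \eqref{eq:radon} with $s=0$ and the Cauchy--Schwarz inequality give the claim.
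\end{proof}

We have $R(\partial u)=\partial_zRu$ and $\partial p\,\partial u=\partial(u\partial p)-u\partial^2p$. Also, $\eps-1$ is obtained from $\partial_zRf$ by a bounded Fourier multiplier. Expanding $\partial p$ in coordinates, \eqref{eq:radon} therefore gives
\begin{equation}\label{eq:Z}
\|Z_k[u]\|_{L^\infty}\le C\|Z_k[u]\|_{H^1}\le C\|u\|_2,\qquad\int\|Z_k[u]\|_{H^s}^2\bar\lambda(dk)\le C\|u\|_s^2.
\end{equation}
Supremum bounds for $\eps-1$ extend to $\{\im z\ge0\}$ by the maximum principle.

\begin{lemma}\label{lem:strong}
Let $(f,p)$ and $(f',p)$ be $\kappa$-admissible. With $C$ depending on $f,f'$ only through $\|f\|_2+\|f'\|_2$,
\[
\|(A,\beta)[f]\|_{H^{s+1}_{\rm ul}}\le C\|f\|_s,\qquad\|(A,\beta)[f]-(A,\beta)[f']\|_{H^1_{\rm ul}}\le C\|f-f'\|_0 .
\]
\end{lemma}
\begin{proof}
Each argument $a_k$ of $R^*$ in \eqref{eq:coefficients} is a linear function of $Z_k$ divided by $\Delta$. Here $\Delta\ge\kappa$ is a polynomial in $w$, $Z_k$ and $\bar Z_k$. As $Z_k$ is bounded, the Moser composition estimate gives $\|a_k\|_{H^s}\le C\|Z_k\|_{H^s}$. We also have the pointwise bound
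\begin{equation}\label{eq:pointwise}
|a_k[f]-a_k[f']|\le C|Z_k[f-f']|.
\end{equation}
Now apply \eqref{eq:dual} and \eqref{eq:Z}.
\end{proof}

We call $(\nu_n,\lambda_n,p_n)$ an \emph{approximating sequence} if $p_n\to p$ in $C^1([0,T];C_b^\infty)$, and either all $(\nu_n,\lambda_n)$ are the continuum parameters or they are lattice parameters with $\nu_n\to0$.

\begin{lemma}\label{lem:consistency}
Let $p$ be $\kappa$-admissible along $f\in\mathcal X$ in the continuum, and take an approximating sequence. There is $r_0>0$ such that, for large $n$ and all $f'\in B(f,r_0)$, $p_n$ is $\kappa/2$-admissible along $f'$ for $(\nu_n,\lambda_n)$, and
\[
|J_n(f',p_n)-J(f,p)|\le C\sup_\tau\|f'_\tau-f_\tau\|_2+o(1).
\]
If $f$ is regular, then also $\int_0^T\|(\FP^n_{f,p_n}-\FP_{f,p})^*f\|_0\,d\tau\to0$.
\end{lemma}
\begin{proof}
The map $(\hat k,h,u)\mapsto Ru\in H^s$ is continuous on $S^2\times[0,\infty)\times X^s$. For Schwartz $u$ this is dominated convergence, and the general case follows from \eqref{eq:radon}. Hence $Z^n_k[f_\tau]\to Z_k[f_\tau]$ in $H^1$, uniformly in $\tau$ and for bounded $k$. For large $k$, both $\eps$ and $\Delta$ are within $C|w|$ of $1$. Together with \eqref{eq:Z}, this gives admissibility.

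The function $\log(\Delta/|\eps|^2)$ vanishes to second order at $Z=0$. So its integral in $z$ is Lipschitz in $Z\in H^1$ on bounded admissible sets. Thus $|H_n(f',p_n)-H_n(f,p_n)|\le C\|f'-f\|_2$. The integrands in $k$ are continuous on $\{k\ne0\}$, converge locally uniformly, and are bounded by $C|k|w^2$. Hence the Riemann sums converge, and $J_n(f,p_n)\to J(f,p)$.

If $f$ is regular, the same reasoning shows that the coefficients \eqref{eq:coefficients} and their first derivatives are bounded and converge at each $(\tau,v)$. Dominated convergence gives the last claim.
\end{proof}

\begin{lemma}\label{lem:measures}
Consider lattice parameters. Then $\|Z_k[u]\|_{L^\infty}\le\Pi|u|_{-9}$ for finite signed measures $u$. Let $g,g'$ be probability measures, let $(g,p)$ be $\kappa$-admissible, and let $|g-g'|_{-9}+\|\varphi\|_{C^2}\le1/\Pi$. Then $(g',p+\varphi)$ is $\kappa/2$-admissible, and
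\begin{gather}
|H(g,p)|+\|(A,\beta)[g]\|_{C^8}\le\Pi,\notag\\
|H(g,p)-H(g',p)|+\|(A,\beta)[g]-(A,\beta)[g']\|_{C^8}\le\Pi|g-g'|_{-9},\notag\\
|H(g,p+\varphi)-H(g,p)-\la g,\FP_{g,p}\varphi\ra|\le\Pi\|\varphi\|_{C^2}^2.\label{eq:taylor}
\end{gather}
\end{lemma}
\begin{proof}
Here $h\ge L^{-2}$ and $\eps-1=w\la g,(h+i(\hat k\cdot v-z))^{-2}\ra$. The functions $P_h$ and $(h+i\,\cdot)^{-2}$, and their derivatives up to order $10$, are bounded by $\Pi$ in $L^1\cap L^\infty$. This gives the first claim, as well as $\|Z_k[g]\|_{L^1\cap L^\infty}\le\Pi$ and $\|R^*a\|_{C^8}\le\Pi\|a\|_{L^\infty}$.

Replacing $p$ by $p+\varphi$ changes $\Delta$ by a term linear in $\varphi$ and a term quadratic in $\varphi$. In $L^1\cap L^\infty$ they have size $\Pi\|\varphi\|_{C^2}$ and $\Pi\|\varphi\|^2_{C^2}$. Replacing $g$ by $g'$ changes $\eps$ and $\Delta$ by $\Pi|g-g'|_{-9}$ in $L^\infty$. It changes $(\Theta_1+\Theta_2)/|\eps|^2$ by the same amount in $L^1$, because the numerator is quadratic in $Z$. All the claims now follow from \eqref{eq:H}, \eqref{eq:coefficients}, Taylor's formula and $\bar\lambda(\R^3)\le C$.
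\end{proof}

\section{Regularity and Stability of the Biased Equation}

\begin{lemma}\label{lem:energy}
Let $A\ge0$ be symmetric, let $A,\beta\in C([0,T];C_b^\infty)$, and let $\partial_\tau u=\nabla\cdot(A\nabla u-\beta u)+F$. Then, for $s\ge4$,
\begin{align*}
\tfrac d{d\tau}\|u\|_0&\le C\|(A,\beta)\|_{C^2}\|u\|_0+\|F\|_0,\\
\tfrac d{d\tau}\|u\|_s&\le C\|(A,\beta)\|_{H^s_{\rm ul}}\|u\|_s+C\|(A,\beta)\|_{H^{s+1}_{\rm ul}}\|u\|_{s-1}+\|F\|_s .
\end{align*}
For arbitrary coefficients $A',\beta'$,
\begin{equation}\label{eq:forcing}
\|\nabla\cdot(A'\nabla f-\beta'f)\|_0\le C\|(A',\beta')\|_{H^1_{\rm ul}}\|f\|_3.
\end{equation}
\end{lemma}
\begin{proof}
Apply $\nabla^n$ for $n\le s$, and pair with $\la v\ra^4\nabla^nu$. After integration by parts, the terms $\nabla\cdot(A\nabla\nabla^nu)$ and $\beta\cdot\nabla\nabla^nu$ contribute at most $C\|(A,\beta)\|_{C^2}\|u\|_n^2$. This proves the first estimate.

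With $y=\nabla^{n-1}u$, the only other term containing $n+1$ derivatives of $u$ is a multiple of
\[
\partial_jA_{ab}\,\partial_jy\cdot\partial_a\partial_by=\partial_jA_{ab}\big[\partial_a(\partial_jy\cdot\partial_by)-\tfrac12\partial_j(\partial_ay\cdot\partial_by)\big].
\]
One integration by parts gives the same bound for it. The remaining terms are products $\nabla^i(A,\beta)\nabla^ju$ with $i\le s+1$, $j\le s$ and $i+j\le s+2$. For $j=s$ use $H^s_{\rm ul}\subset C_b^2$. For $j<s$ use, on unit cubes, that $H^m\cdot H^{m'}\subset L^2$ when $m,m'\ge0$ and $m+m'\ge2$. The same product rule gives \eqref{eq:forcing}.
\end{proof}

These estimates are uniform when a small multiple of the identity is added to $A$. So the linear equation is solvable in $\bigcap_sX^s$ by vanishing viscosity, and for $F=0$ it preserves positivity and mass. By Lemmas \ref{lem:strong} and \ref{lem:energy}, $\kappa$-admissible solutions of \eqref{eq:biased} satisfy
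\begin{equation}\label{eq:tame}
\tfrac d{d\tau}\|f\|_s\le C(s,\kappa,\|f\|_2)\,\|f\|_{s-1}\|f\|_s,\qquad s\ge4.
\end{equation}

\begin{prop}\label{prop:wellposed}
(i) Let $f_0\in\bigcap_sX^s$ be a probability density, with $(f_0,p_0)$ $\kappa$-admissible. Then \eqref{eq:biased} has a unique admissible solution in $\bigcap_sC([0,T_0];X^s)$. It consists of probability densities, and $T_0>0$ depends only on $W,p,\kappa$ and $\|f_0\|_4$.

(ii) Let $f$ be regular on $[0,T]$ in the continuum, with $\kappa$-admissible bias $p$, and take an approximating sequence. For large $n$, the solution $f^n$ with datum $f_0$ exists on $[0,T]$ and is $\kappa/2$-admissible. Moreover $f^n\to f$ in $C([0,T];X^s)$ for every $s$.
\end{prop}
\begin{proof}
(i) Start from the constant path $f_0$, and iterate by solving the linear equation whose coefficients are given by the previous iterate. By Lemmas \ref{lem:strong} and \ref{lem:energy}, on a short interval the iterates stay below $2\|f_0\|_4$ in $X^4$, and their time derivatives are bounded in $X^2$. By \eqref{eq:Z} they remain $\kappa/2$-admissible. Induction on $s$ bounds them in every $X^s$ on the same interval. The $X^0$ estimate, \eqref{eq:forcing} and Lemma \ref{lem:strong} give contraction in $C([0,T_0];X^0)$, and uniqueness among admissible solutions bounded in $X^4$. Interpolation gives convergence in every $X^s$.

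(ii) Let $r_0$ be as in Lemma \ref{lem:consistency}. As long as $\|f^n-f\|_3<r_0$, the solution $f^n$ is $\kappa/2$-admissible. By \eqref{eq:tame} and induction, it is then bounded in every $X^s$ uniformly in $n$. The $X^0$ estimate, \eqref{eq:forcing} and Lemma \ref{lem:strong} give
\[
\tfrac d{d\tau}\|f^n-f\|_0\le C\|f^n-f\|_0+\|(\FP^n_{f,p_n}-\FP_{f,p})^*f\|_0 .
\]
So $\|f^n-f\|_0\to0$ uniformly, by Lemma \ref{lem:consistency}. By interpolation the same holds in every $X^s$. For large $n$ the threshold $r_0$ is never reached, and (i) continues the solution up to time $T$.
\end{proof}

Our last estimate compares a smooth solution with a measure-valued approximate solution. The loss is only polynomial in $L$, because no factor $\Pi$ enters the exponent in Gronwall's inequality. We use Oleinik's estimate \cite[Section 3.2]{SV}: if $A\ge0$ and $A,\beta\in C([0,T];C_b^\infty)$, the backward equation $\partial_\tau\varphi+\nabla\cdot(A\nabla\varphi)+\beta\cdot\nabla\varphi=0$ is solvable in $C_b^\infty$. For $n\ge2$, its propagator is bounded on $C^n_b$ in terms of $T$ and the $C^{n+1}$ norms of $A$ and $\beta$.

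\begin{prop}\label{prop:weak}
Let $f$ be as in Section \ref{sec:apriori} and let $T'\le T$. Let $(g_\tau)_{\tau\le T'}$ be a weakly continuous path of probability measures with $\sup_\tau|g_\tau-f_\tau|_{-1}\le1/\Pi$. Put $r_\tau=g_\tau-f_0-\int_0^\tau\FP_{g,p}^*g\,d\tau'$. Then
\[
\sup_{\tau\le T'}|g_\tau-f_\tau|_{-1}\le\Pi\sup_{\tau\le T'}|r_\tau|_{-7}^{1/9}.
\]
\end{prop}
\begin{proof}
We omit $p$ from the notation. By Lemma \ref{lem:measures}, $(g,p)$ is $\kappa/2$-admissible and $|Z_k[g]|\le C$. Split $g-f=u+y$, where $u$ is the smooth solution of
\[
\partial_\tau u=\FP_f^*u+(\FP_g-\FP_f)^*f,\qquad u_0=0.
\]
By \eqref{eq:pointwise}, $a_k[g]-a_k[f]$ is the sum of a function bounded by $C|Z_k[u]|$ and a function bounded by $C|Z_k[y]|\le\Pi|y|_{-9}$. Apply \eqref{eq:dual} and \eqref{eq:Z} to the first, and $\|R^*a\|_{C^1}\le\Pi\|a\|_{L^\infty}$ to the second. This gives
\[
\|(A,\beta)[g]-(A,\beta)[f]\|_{H^1_{\rm ul}}\le C\|u\|_0+\Pi|y|_{-9}.
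\]
By Lemma \ref{lem:energy} and Gronwall's inequality, $\sup_\tau\|u\|_0\le\Pi\sup_\tau|y|_{-9}$.

The remainder $y-r$ vanishes at time $0$ and satisfies, weakly,
\[
\partial_\tau(y-r)=\FP_f^*(y-r)+\FP_f^*r+(\FP_g-\FP_f)^*(g-f).
\]
By Lemma \ref{lem:strong}, the coefficients of $\FP_f$ are bounded in $C^{10}$ uniformly in $N$. Test the equation against the backward solution, and use Oleinik's estimate in $C^9$ and Lemma \ref{lem:measures}. We obtain
\[
\sup_\tau|y|_{-9}\le C\sup_\tau|r|_{-7}+\Pi\sup_\tau\big(|g-f|_{-9}\,|g-f|_{-7}\big).
\]
Since $g-f$ has total variation at most $2$, interpolation gives $|g-f|_{-j}\le C|g-f|_{-9}^{j/9}$ for $j\le9$. Thus $x=\sup_\tau|g-f|_{-9}$ satisfies
\[
x\le\Pi\sup_\tau|r|_{-7}+\Pi x^{16/9}.
\]
By the smallness hypothesis, the last term is at most $x/2$. The interpolation inequality with $j=1$ finishes the proof.
\end{proof}

\end{document}
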